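\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\def\t{\mathbf{t}}
\def\M{\bar{\mathcal{M}}}
\def\Q{\mathbb{Q}}
\def\K{\mathcal{K}}
\def\L{\mathcal{L}}
\def\T{\mathcal{T}}
\def\Z{\mathcal{Z}}
\def\R{\mathcal{R}}
\def\V{\mathbb{V}}
\def\MM{\mathbb{M}}
\def\TT{\mathbb{T}}
\def\m{\mathfrak{m}}
\def\y{\mathsf{y}}
\def\F{\mathsf{F}}
\def\NE{\mathrm{NE}}
\def\rk{\operatorname{rk}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title{A blow-up formula in quantum K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog of Iritani's decomposition theorem in $g=0$ permutation-equivariant quantum K-theory. It covers blow-ups along arbitrary smooth centers, and the flips and flops given by simple wall-crossings.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

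Let $Y$ be a smooth complex projective variety, and $K(Y)=K^0_{top}(Y)\otimes\Q$.
On the space $\M_{0,1+n}(Y,d)$ of stable maps, with marked points $0,\dots,n$, we have Lee's sheaf $\mathcal O^{vir}$ \cite{Lee}, the cotangent lines $L_i$ and the evaluation maps $ev_i$.
Write
\[\K=\Q[q^{\pm1},(1-q^k)^{-1}:k\ge1]=\K_+\oplus\K_-,\]
where $\K_+=\Q[q^{\pm1}]$ and $\K_-$ consists of the functions that are regular at $0$ and vanish at $\infty$.
Scalars are taken in a ring of formal series that carries Adams operations $\Psi^k$ and contains the Novikov monomials $Q^d$.
For a small (topologically nilpotent) series $\t$ with coefficients in $K(Y)\otimes\K_+$, Givental's function \cite{VII} is
\[J(\t)=1-q+\t+\sum_{n,d}Q^d\,(ev_0)_*\left(\frac{\mathcal O^{vir}}{1-qL_0}\prod_{i=1}^n(ev_i^*\t)(L_i)\right)^{S_n}.\]
Its range is the cone $\L_Y$.
For $t$ independent of $q$, define
\[M_t\phi=\frac{d}{d\epsilon}J(t+\epsilon\phi)\Big|_{\epsilon=0},\qquad (1-q)\frac{d}{d\epsilon}M_{t+\epsilon\phi}\Big|_{\epsilon=0}=M_t\circ(\phi\,\star_t),\]
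where $\Psi^k\epsilon=\epsilon^k$.
The \emph{quantum K-module} $\T_{Y,t}$ is the image under $M_t$ of all series with coefficients in $K(Y)\otimes\K_+$.
The product $\star_t$ makes $\T_{Y,t}/(1-q)$ into the big quantum K-ring $QK(Y)_t$.

For a virtual bundle $V$ on $Y$, let $\V=R\pi_*ev^*V-ev_0^*V$, where $\pi$ is the universal curve.
Multiplying $\mathcal O^{vir}$ by $(-1)^{\rk\V}\det\V$ gives the theory of \emph{level} $V$, which we indicate by a superscript $V$.
Up to the sign, this is the level structure of Ruan and Zhang \cite{RZ}.

The operators $M_t$ are also the $g=0$ input in higher genus, for instance in Tang's $g=1$ formula \cite{Tang}.
We ask how they change under birational transformations.
In cohomology, Iritani \cite{Iri} proved that the quantum $D$-module of the blow-up of $X$ along $Z$ splits into that of $X$ and $\operatorname{codim}Z-1$ copies of that of $Z$, when the exceptional Novikov variable $y$ is sent to $\infty$.
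Gu, Yu and Yu \cite{GYY} extended this to simple wall-crossings.
The passage to $y=\infty$ relies on the grading of quantum cohomology, which K-theory lacks.
In K-theory, Gonz\'alez and Woodward \cite{GW} proved a wall-crossing formula for gauged invariants, and Gonz\'alez \cite{Gon} showed that the quantum Kirwan map turns shift operators into Novikov monomials.
To our knowledge, no decomposition of quantum K-theory under blow-ups was known.

\begin{thm}
Let $X_+\dashrightarrow X_-$ be a simple wall-crossing with center $Z$, and let $\ell$ be an integer.
There are a free $A[[Q,\theta]]$-module $\MM$ of finite rank with operators $D_H$ and $(1-q)\partial_i$, small parameters $t_\pm,s_\pm$, and isomorphisms
\begin{align*}
\MM\otimes A_0[[Q,\theta]]&\cong\T^{-\ell P}_{X_+,t_+}\oplus[\ell>r_+]\,\Z_+\oplus[\ell<r_-]\,\Z_-,\\
\MM\otimes A_\infty[[Q,\theta]]&\cong\T^{-\ell P}_{X_-,t_-}\oplus[\ell<r_+]\,\Z_+\oplus[\ell>r_-]\,\Z_-
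\end{align*}
that intertwine these operators.
Here $\Z_\pm=\T_{Z,s_\pm}^{N_\pm}$ has rank $|\ell-r_\pm|\dim K(Z)$, and a summand is present when the condition in brackets holds.

At $q=1$, the module $\MM$ becomes a commutative algebra, and its two expansions are isomorphic to the corresponding products of quantum K-rings.
The $\partial_i$-derivatives of the parameters form a basis of each product.
\end{thm}

The terms in the theorem have the following meaning.
\begin{enumerate}
\setcounter{enumi}{-1}
\item
A \emph{simple wall-crossing} is given by a smooth projective $\mathbb C^*$-variety $W$ with three fixed components $X_+,Z,X_-$ and a free action elsewhere.
Let $z$ be the standard character.
We require that $X_\pm$ is a divisor, with conormal bundle $x_\pm=(zP)^{\pm1}$ for a non-equivariant line bundle $P$ on $X_\pm$.
We also require that $N_{Z/W}=zN_+\oplus z^{-1}N_-$ with $r_\pm=\rk N_\pm\geq1$.
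Following the orbits replaces $\mathbb P(N_+)\subset X_+$ by $\mathbb P(N_-)\subset X_-$.
Let $a_\pm$ be the class of an orbit joining $Z$ to $X_\pm$.
The Kirwan map $\kappa_\pm$ restricts an equivariant class to $X_\pm$ and sets $z=P^{-1}$.
\item
Let $\NE$ be the set of integral numerical classes in the closed cone of curves of $W$.
By $[[Q,\theta]]$ we mean series in $Q^\beta$, $\beta\in\NE$, and in independent variables $\Psi^k\theta^i$, where $k\geq1$ and $1\le i\le\rk\MM$.
Fix an ample class $\omega$, and set $\deg Q^\beta=\omega\cdot\beta$ and $\deg\Psi^k\theta^i=k$.
Let $\m$ denote the terms of positive degree.
The Adams operations raise $Q^\beta,y,z$ to their $k$-th powers.
\item
Let $A=\Q[y^{\pm1},q^{\pm1}]$. If $\ell=r_+$ or $\ell=r_-$, we also invert all $1-q^ny$, $n\in\mathbb Z$.
The ring $A$ embeds in $A_0=\K_+((y))$ and in $A_\infty=\K_+((y^{-1}))$.
\item
The theory of $X_\pm$ is taken over $\Q((y^{\pm1}))[[Q,\theta]]$.
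A curve class $d$ has Novikov monomial $Q^{\bar d}y^{-\deg_dP}$, where $\bar d=d\pm(\deg_dP)a_\pm$.
\item
In $\Z_\pm$, the theory of $Z$ is taken over $\Q((z^{\pm1}))[[Q,\theta]]$, with Novikov monomials $Q^dz^{\pm\deg_dN_\pm}$.
The variable $y$ acts by the $q$-difference operator
\begin{equation}\label{yZ}
\begin{aligned}
y&=q^\ell(-z)^{\ell-r_+}\det N_+^\vee\;q^{z\partial_z}&&\text{on }\Z_+,\\
y&=(-qz)^{\ell-r_-}\det N_-\;q^{z\partial_z}&&\text{on }\Z_-.
\end{aligned}
\end{equation}
\item
Let $\partial_i=\partial/\partial\theta^i$.
For an equivariant line bundle $H$ on $W$, the operator $D_H$ substitutes $Q^\beta\mapsto q^{-H\cdot\beta}Q^\beta$ and multiplies by $H$.
On $X_\pm$ this means multiplying by $\kappa_\pm(H)$ and also substituting $y\mapsto q^{-n}y$, where $z^n$ is the weight of $H|_Z$.
This is the usual finite-difference operator in the Novikov variables of $X_\pm$.
\end{enumerate}

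Let $\tilde X$ be the blow-up of $X$ along a connected smooth $Z$ of codimension $r\geq2$, with normal bundle $N$ and exceptional divisor $E$.
Take $W=Bl_{Z\times0}(X\times\mathbb P^1)$.
Then $X_+=\tilde X$, $X_-=X$, $N_+=N$ and $N_-=\mathcal O$.
The bundle $P$ is $\mathcal O(E)$ on $\tilde X$ and trivial on $X$, and $y$ counts lines in the fibers of $E$.
The two expansions of $\MM$ are
\[\begin{array}{c|c|c|c}
&y=0&y=\infty&\text{rank of }\T_Z^N\\ \hline
\ell=0&\T_{\tilde X}\oplus\T_Z&\T_X\oplus\T_Z^N&r\dim K(Z)\\
\ell=1&\T_{\tilde X}^{-\mathcal O(E)}&\T_X\oplus\T^N_Z&(r-1)\dim K(Z)
\end{array}\]
The first row concerns Lee's untwisted theory of $\tilde X$, which has to be completed by one extra copy of $Z$.
The second row has exactly the shape of Iritani's theorem.
For a flop with $r_+=r_-=\ell$ no copy of $Z$ occurs, and we get a K-theoretic crepant transformation theorem.
All results here are in genus $0$.

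The use of $W$, shift operators and a discrete Fourier transform follows Iritani \cite{Iri}.
For linear sigma models, a window of good levels, with extra vacua outside it, appears in \cite{JMNT,HMSZ}.
Our basis of $\MM$ is modeled on the windows of \cite{HL}.
Two steps of the proof are new.
We identify the Fourier transform with an inverse quantum Lefschetz transformation, and this replaces stationary phase.
We obtain finiteness in $y$ by a division argument, and this replaces the grading.

Section 1 contains the proof of Theorem 1.
Section 2 works out the blow-up of a point, and shows that the extra copy of $Z$ cannot be split off.
Section 3 proves (in Theorem 2) that for $r_-\le\ell\le r_+$ and $r_+\ge2$, the big quantum product of $X_+$ is itself rational in $y$.
The appendix proves three lemmas on twisted cones.

\section{Proof of Theorem 1}

\subsection{Twisted cones}

For small $U$, set
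\[\Gamma(U)=\exp\sum_{k\geq1}\frac{\Psi^kU}{k(1-q^k)},\qquad\text{so that}\quad\Gamma(qU)=\lambda_{-1}(U)\Gamma(U).\]
Here $\Psi^kq=q^k$.
For $k\in\mathbb Z$, set $e_k(x)=\prod_{c\le0}(1-q^cx)\big/\prod_{c\le k}(1-q^cx)$.
We use three theorems of Givental.
\begin{enumerate}
\item[(G1)]
\cite[Theorem 2]{VII} Each point of $\L_Y$ lies in $(1-q)\T_{Y,t}$ for a unique small $t$, and $J(t)=(1-q)M_t1$.
The product $\star_t$ is commutative and associative, with unit $1$.
The same holds for equivariant and twisted theories; see also \cite{XI,RZ}.
\item[(G2)]
\cite[Theorem 1]{VIII} Let $\mu$ be a small variable, $V$ a line bundle and $n$ an integer.
The cone $\L_Y$ is preserved by multiplication by $\Gamma(\mu)$.
It is also preserved by multiplying each $Q^d$-term by $\Gamma(n\mu V^{-1}q^{1+\deg_dV})$.
\item[(G3)]
\cite[Corollary 3]{XI} Twisting $\mathcal O^{vir}$ by $1/\lambda_{-1}(\mu\V^\vee)$ multiplies the cone by $\Gamma(q\mu V^\vee)$.
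Twisting by $1/\lambda_{-1}(\mu\V)$ multiplies it by $\Gamma(-\mu V)$.
Several such twists may be combined.
\end{enumerate}
These are identities of formal series.
They survive every substitution that commutes with the Adams operations and under which each coefficient remains a finite sum.
Differentiating (G1) gives
\begin{equation}\label{tangent}
f+\epsilon g+O(\epsilon^2)\in\L_Y,\quad f\in(1-q)\T_{Y,t}\quad\Longrightarrow\quad g\in\T_{Y,t}.
\end{equation}

The next three lemmas are proved in the appendix.
For a variable $u$ with $\Psi^ku=u^k$, let $\R$ be $\Q[u^{\pm1},q^{\pm1}]$ with all $1-q^iu^j\neq0$ inverted.
Let $\R_+$ be the subring in which only those with $j\ne0$ are inverted, and let $B=\Q[u^{\pm1},(1-u^j)^{-1}:j\geq1]$.

\begin{lemma}\label{cont}
We have $\R=\R_+\oplus(B\otimes\K_-)$.
Let $f$ be a power series in variables other than $u$, with coefficients in $K(Y)\otimes\R$ and constant term $1-q$.
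Suppose that the Novikov monomials of nonzero classes have positive degree in these variables.
Allow twists by Euler classes whose weights are nonzero powers of $u$.
Then the equation $f=J(\t)$ makes sense for $\t$ with coefficients in $K(Y)\otimes\R_+$.
It holds if and only if the expansion of $f$ at $u=0$ lies on the cone, and likewise at $u=\infty$.
\end{lemma}

\begin{lemma}\label{QL}
Let $V$ be a line bundle and $n$ an integer.
Give integer weights to those variables that $\Psi^k$ raises to the $k$-th power, and weight $0$ to the others.
Suppose that the Novikov monomial of $d$ has weight $\deg_dV$.
Let $h=\sum_kh_k\in\L_Y$, with $h_k$ of weight $k$.
\begin{enumerate}
\item
For a new small variable $\mu$, the series $\sum_kh_k\,e_k(\mu V^{-1})^n$ lies on the cone twisted by $\lambda_{-1}(\mu\V^\vee)^{-n}$.
\item
The series $\sum_kh_k\,\big((-V)^kq^{-k(k+1)/2}\big)^n$ lies on $\L_Y^{nV}$.
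\end{enumerate}
\end{lemma}

\begin{lemma}\label{ARR}
For small $\mu$, the cone twisted by $1/\big(\lambda_{-1}(\mu^{-1}\V_1^\vee)\lambda_{-1}(\mu\V_2^\vee)\big)$ is $\Gamma\big(\mu(qV_2^\vee-V_1)\big)\L_Y^{V_1}$, where $\L_Y^{V_1}$ has Novikov monomials $Q^d\mu^{\deg_dV_1}$.
\end{lemma}

When only the Novikov variables have weights, Lemma \ref{QL} is the quantum Lefschetz theorem of \cite{XI} together with the level formula of \cite{GY}.
Lemma \ref{ARR} is close to \cite{Yan}.

\subsection{The classical K-theory of $W$}

Let $K_{eq}(W)$ be the rational equivariant $K^0$-group, and put $\alpha_\pm(z)=\lambda_{-1}(z^{\mp1}N_\pm^\vee)$.
This Laurent polynomial has width $r_\pm$, and its extreme coefficients are invertible in $K(Z)$.
The moment map of $W$ is equivariantly perfect \cite{HaLa}, which gives the following.
\begin{itemize}
\item Restriction to the fixed locus is injective, and restriction to $X_\pm$ is onto.
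\item The classes vanishing on $X_\pm$ restrict to exactly the multiples of $\alpha_\pm$ on $Z$.
\item The classes vanishing on $Z$ and $X_\mp$ are the push-forwards from $X_\pm$.
\item The Euler pairing $(\cdot,\cdot)$ is perfect over $\Q[z^{\pm1}]$.
\end{itemize}

Let $\bar K$ be $K_{eq}(W)$ modulo the push-forwards from $X_+$ and $X_-$.
The restriction $\phi_Z$ to $Z$ is defined on $\bar K$, and we have exact sequences
\begin{equation}\label{exact}
0\to K(Z)[z^{\pm1}]\xrightarrow{\ j_\pm\ }\bar K\xrightarrow{\ \kappa_\pm\ }K(X_\pm)\to0.
\end{equation}
Here $j_\pm(u)$ is represented by a class that vanishes on $X_\pm$ and restricts to $\alpha_\pm u$ on $Z$.

Write $\langle n\rangle=\max(n,0)$, and define $w$ by either of the equivalent formulas
\begin{equation}\label{width}
w=r_++\langle\ell-r_+\rangle+\langle r_--\ell\rangle=r_-+\langle r_+-\ell\rangle+\langle\ell-r_-\rangle.
\end{equation}
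Let $\bar K^w\subset\bar K$ consist of the $\phi$ such that $\phi_Z$ involves only $z^n$ with $-w<n\le0$.
Division by $\alpha_\pm$ in \eqref{exact} shows that
\begin{equation}\label{dim}
\dim\bar K^w=\dim K(X_\pm)+(w-r_\pm)\dim K(Z).
\end{equation}
Choose classes $\phi_1=1,\phi_2,\dots$ in $K_{eq}(W)$ that lift a basis of $\bar K^w$, and set $\theta=\sum_i\theta^i\phi_i$.

We check that the Novikov monomials in (3) of the introduction make sense.
Let $\omega'$ be ample on $W$, and let $0<s<\omega'\cdot a_\pm$ be rational.
Then $X_\pm$ is a GIT quotient of $W$ with polarization $\omega'\pm s\,c_1(P)$.
Letting $s\to\omega'\cdot a_\pm$ gives $\omega'\cdot\bar d\ge0$ for effective $d$, so $\bar d\in\NE$.
The degree of $d$ in this polarization is $\omega'\cdot\bar d\mp(\omega'\cdot a_\pm-s)\deg_dP$.
Hence each monomial comes from finitely many $d$, and for fixed $\bar d$ the exponents of $y^{\pm1}$ are bounded below.
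They are positive if $\bar d=0$ and $d\neq0$.

\subsection{Localization and shift operators}

Let $M=M_\theta$ and $\TT=\T_{W,\theta}$ be the equivariant objects for $W$, over $\Q[z^{\pm1}][[Q,\theta]]$.
We write $f_F$ for the restriction of $f$ to a fixed component $F$.

\begin{lemma}\label{loc}\
\begin{enumerate}
\item
The series $J(\theta)_F$ lies on the cone of $F$ twisted by the inverse Euler class of $N_{F/W}$, in the sense of Lemma \ref{cont} with $u=z$.
\item
For $f\in\TT$, the coefficients of $Q^\beta$ in $f_{X_\pm}$ lie in $e_k(x_\pm)\cdot K(X_\pm)\otimes\K[z^{\pm1}]$, where $k$ is the largest integer with $\beta-ka_\pm\in\NE$.
\item
If $\phi\in K_{eq}(W)$ vanishes on $X_\pm$, then $(M\phi)_{X_\pm}$ is divisible by $Q^{a_\pm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply virtual localization \cite{Qu}, as in \cite{Brown,II}.
The fixed components with $ev_0\in F$ are of two kinds.
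In the first kind, the point $0$ lies on a $j$-fold cover of an orbit closure.
Then $L_0^j$ is the cotangent line of that orbit, so the contribution has coefficients in $K(F)\otimes\R_+$.
Let $\t$ be $\theta_F$ plus all these contributions.

In the second kind, the point $0$ lies on a stable map to $F$.
Each of its other special points is a marked point, or a node at which a curve of the first kind is attached.
Smoothing such a node replaces $q$ by the cotangent line of the node, and the attached curves are permuted like marked points.
So these components add up to the twisted sum in $J(\t)$.
This proves (1).

For (2), take $F=X_\pm$.
In the first kind we have $L_0^j=ev_0^*x_\pm$ and $\beta-ja_\pm\in\NE$, so $j\le k$.
In the second kind $(1-L_0^N)^N$ acts by zero for a suitable $N$.
Thus multiplication by $(1-q^N)^N/e_k(x_\pm)$ gives a Laurent polynomial in $q$.
Its coefficients lie in $K(X_\pm)[z^{\pm1}]$, because those of the expansion of $f_{X_\pm}$ at $q=0$ do.

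For (3), a fixed curve that contributes must leave $X_\pm$, so it contains an orbit ending on $X_\pm$.
\end{proof}

Define an operator $\y$ on localized classes by
\begin{gather*}
(\y f)_{X_+}=\frac{Q^{a_+}}{1-qx_+}f_{X_+}(qz),\qquad(\y f)_{X_-}=Q^{-a_-}(1-x_-)f_{X_-}(qz),\\
(\y f)_Z=\frac{\alpha_+(z)}{\alpha_-(qz)}f_Z(qz),
\end{gather*}
and put $\mathsf S_\pm=Q^{a_\pm}\y^{\mp1}$.
On $X_\pm$, $Z$ and $X_\mp$, the operator $\mathsf S_\pm$ carries the Novikov factors $1$, $Q^{a_\pm}$ and $Q^{a_++a_-}$ respectively.

\begin{prop}\label{shift}
The module $\TT$ is preserved by $\mathsf S_\pm$, by $D_H$, by $(1-q)\partial_i$, and by the substitution $\Psi^k\theta^i\mapsto q^k\Psi^k\theta^i$.
\end{prop}

\begin{proof}
For $(1-q)\partial_i$ this is the definition of $\star_\theta$.
For the other operators we follow \cite{Iri17}.
Consider a $W$-bundle over $\mathbb P^1$ with a lift of the rotation, where $q$ is the cotangent weight at $0$.
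Take genus $0$ stable maps in section classes.
Put a lift of $\theta$ at the permuted points, and put the push-forwards of $\phi$ and $\psi$ from the fibers over $0$ and $\infty$ at two more points.
The Euler characteristics form a series with coefficients in $\Q[z^{\pm1},q^{\pm1}]$.
A fixed curve is a constant section with trees in these two fibers.
So localization writes the series as
\begin{equation}\label{pair}
\big((M\psi)|_{q\mapsto q^{-1}},\ \mathsf O\,M\phi\big)
\end{equation}
for an operator $\mathsf O$ that depends on the data.

For $W\times\mathbb P^1$ we get $\mathsf O=1$.
This gives a pairing on $K_{eq}(W)[q^{\pm1}][[Q,\theta]]$ that deforms the Euler pairing, and is therefore perfect.
Comparing with \eqref{pair}, we see that every $\mathsf O$ arising in this way has $\mathsf OM\phi\in\TT$.

On $W\times\mathbb P^1$, linearize $\mathcal O(1)$ with weights $q^{-1}$ at $0$ and $1$ at $\infty$.
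Lifting $\theta$ to $\theta\boxtimes\mathcal O(-1)$ gives the substitution in the statement.
Next insert the Deligne pairing of $ev^*H$ and $ev^*\mathcal O(1)$.
It restricts to $H_F\,q^{-H\cdot\beta}$, where $\beta$ is the class of the trees over $0$, so it gives $\mathsf O=D_H$.

Finally take the Seidel space $(W\times(\mathbb C^2\setminus0))/\mathbb C^*$, to which $\theta$ descends.
Choose the sign of the action so that the normal direction to $X_\pm$ becomes $\mathcal O(-1)$ on constant sections.
Then $z$ is replaced by $q^{\mp1}z$ in the fiber over $0$.
The classes of the constant sections through $Z$ and $X_\mp$ exceed that through $X_\pm$ by $a_\pm$ and $a_++a_-$.
A conormal direction $x$ of weight $z^{\pm1}$ gives a normal summand $\mathcal O(-1)$, which contributes $1$.
One of the opposite weight gives $\mathcal O(1)$, which contributes $1/((1-x)(1-qx))$.
The pairing in \eqref{pair} already contains $1/(1-x)$.
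The remaining factors are $1-x$ and $1/(1-qx)$, so $\mathsf O=\mathsf S_\pm$.
\end{proof}

The \emph{leading term} of $M\psi\in\TT$ is $\psi$ modulo $\m$.
It can be read off from the restrictions of $M\psi$ to the fixed components.

\begin{lemma}\label{rel}\
\begin{enumerate}
\item
Every push-forward from $X_\pm$ is the leading term of an element of $\mathsf S_\pm\TT$.
\item
If $\phi$ vanishes on $X_\mp$, then $\y^{\pm1}M\phi\in\TT$.
If $\phi$ vanishes on $X_-$ and represents $j_-(u)$, then the leading term of $\y M\phi$ represents $j_+(u(qz))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading term of $\mathsf S_\pm M\phi$ is $(1-x_\pm)\phi_{X_\pm}(q^{\mp1}z)$ on $X_\pm$, and zero on the other fixed components.
Restriction to $X_\pm$ is onto, so (1) follows.

For (2), Lemma \ref{loc}(3) shows that all three restrictions of $\mathsf S_\mp M\phi$ are divisible by $Q^{a_\mp}$.
Hence so is $M^{-1}\mathsf S_\mp M\phi$, and $\y^{\pm1}M\phi=Q^{-a_\mp}\mathsf S_\mp M\phi$ lies in $\TT$.
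When $\phi$ represents $j_-(u)$, the leading term of $\y M\phi$ vanishes on $X_+$ and equals $\alpha_+(z)u(qz)$ on $Z$.
\end{proof}

\subsection{The Fourier transform}

Fix a sign, and write $Y=X_\pm$, $x=x_\pm$ and $S=Q^{a_\pm}y^{\mp1}$.
For $f\in\TT$, regard $f_Y$ as a function of $x$ and define
\[I_\pm(f)=\sum_{j\in\mathbb Z}S^j\,\big[e_j(x)f_Y(q^jx)\big]_{x=1}.\]
We have $e_j(x)e_k(q^jx)=e_{j+k}(x)$ and $\sum_jS^je_j(1)=\Gamma(S)$.
So the formula is defined on the space in Lemma \ref{loc}(2), and
\begin{equation}\label{FT}
I_\pm(x^ne_k)=q^{nS\partial_S}\big(S^{-k}\Gamma(S)\big).
\end{equation}
Thus a monomial $Q^\beta S^j$ occurs only if $\beta+ja_\pm\in\NE$, and
\[I_\pm(f)\in K(Y)\otimes\K((y^{\pm1}))[[Q,\theta]].\]
Modulo $\m$, the transform $I_\pm(M\phi)$ is a power series in $y^{\pm1}$ with constant term $\kappa_\pm(\phi)$.

The definition gives $I_\pm(\mathsf S_\pm f)=SI_\pm(f)$ and $I_\pm(xf)=q^{S\partial_S}I_\pm(f)$.
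In terms of $y$,
\begin{equation}\label{inter}
I_\pm(\y f)=y\,I_\pm(f),\qquad I_\pm(z^{-1}f)=Pq^{y\partial_y}I_\pm(f).
\end{equation}
If $H_Y=\kappa_\pm(H)x^j$, then $H_Z$ has weight $z^n$ with $n=\pm(j+H\cdot a_\pm)$.
It follows that $I_\pm$ commutes with $D_H$.

\begin{prop}\label{red}
The series $I_\pm(J(\theta))$ lies on $\L_{X_\pm}$.
\end{prop}

\begin{proof}
First treat $Q$ and $S$ as independent variables.
The Novikov monomial of $d$ is then $Q^dS^{-\deg_dV}$, where $V=P^{\mp1}$ is the normal bundle of $Y$.
Let $\L^{tw}$ be the twisted cone of Lemma \ref{loc}(1), and put
\[f=J(\theta)_Y,\qquad h=I_\pm(J(\theta))/\Gamma(S).\]
By \eqref{FT}, $h$ is obtained from $f$ by the linear rule
\[x^ne_k(x)\mapsto\Xi^nS^{-k},\qquad\Xi=(1-S)q^{S\partial_S}.\]
So $h$ has coefficients in $K(Y)\otimes\R$ with $u=S$.
Let $f^\infty$ and $h^\infty$ be the expansions at $x=\infty$ and $S=\infty$.
By Lemma \ref{cont}, $f^\infty\in\L^{tw}$.

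Define a continuous linear map
\[\Phi:K(Y)\otimes\K((S^{-1}))\to K(Y)\otimes\K((x^{-1})),\qquad S^{-k}\mapsto e_k(x).\]
The expansion of $e_k$ has coefficients in $\K_+$ and starts with a unit times $x^{-k}$.
So $\Phi$ is bijective, and it restricts to a bijection on series with coefficients in $K(Y)\otimes\K_+$.
Since $xe_k=q^{-k}(e_k-e_{k-1})$, the map $\Phi$ intertwines $\Xi$ with $x$.
Hence $\Phi h^\infty=f^\infty$.

We claim that $\Phi g\in\L^{tw}$ whenever $g\in\L_Y$ and $g\equiv1-q$ modulo $\m$.
Suppose first that the coefficients of $g$ are Laurent polynomials in $S$.
Apply Lemma \ref{QL}(1) with $n=1$ and $\mu=z^{\pm1}$, giving weight $1$ to $S^{-1}$ and weight $0$ to $Q$.
Then set $S=1$.
The result is $\Phi g$ expanded at $x=0$, and Lemma \ref{cont} moves it to $x=\infty$.
A general $g$ is an $S^{-1}$-adic limit of such points, obtained by truncating its input.
In each degree the equation of a cone is continuous, so the claim follows.

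Now let $g\in\L_Y$ have the same $\K_+$-part as $h^\infty$.
Suppose $g\ne h^\infty$, and let $\delta$ be the part of $h^\infty-g$ of lowest degree.
Its coefficients are in $K(Y)\otimes\K_-$.
The series $\Phi\delta$ is the lowest part of the difference of two points of $\L^{tw}$.
In each degree, the $\K_-$-part of such a point depends only on its input in lower degrees.
So $\Phi\delta$, and therefore $\delta$, has coefficients in $K(Y)\otimes\K_+$.
This is a contradiction.

Thus $h^\infty\in\L_Y$.
By Lemma \ref{cont}, the expansion of $h$ at $S=0$ lies on $\L_Y$.
By (G2), so does its product with $\Gamma(S)$.
This is an identity between the coefficients of the monomials in $Q,S,\theta$.
Rewriting it with $S=Q^{a_\pm}y^{\mp1}$ proves the proposition.
\end{proof}

\subsection{The module $\MM$}

Let $\mathsf G$ multiply the coefficient of $y^k$ by $(-P)^kq^{k(k-1)/2}$.
Define four linear maps on $\TT$ by
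\[\F_\pm=\mathsf G^\ell I_\pm,\qquad\F^Z_\pm f=\Gamma_\pm^{-1}f_Z,\qquad\Gamma_\pm=\Gamma\big(z^{\pm1}(qN_\mp^\vee-N_\pm)\big).\]
In $\F^Z_\pm$, the function $f_Z$ is expanded in powers of $z^{\pm1}$.

Proposition \ref{red} and Lemma \ref{QL}(2), with $V=P$, $n=-\ell$ and $y$ of weight $-1$, give $\F_\pm J(\theta)\in\L_{X_\pm}^{-\ell P}$.
Lemmas \ref{loc}(1), \ref{cont} and \ref{ARR} give $\F_\pm^ZJ(\theta)\in\L_Z^{N_\pm}$.
We define $t_\pm$ and $s_\pm$ as the parameters that (G1) attaches to these points.
The same arguments apply to $\theta+\epsilon\phi$ for any $\phi\in K_{eq}(W)$.
So \eqref{tangent} gives
\[\F_\pm(\TT)\subset\T^{-\ell P}_{X_\pm,t_\pm},\qquad\F^Z_\pm(\TT)\subset\Z_\pm.\]

All four maps commute with $D_H$ and $\partial_i$, and they turn
\[\y_\ell=\y\circ(-z)^\ell\]
into $y$.
For $\F_\pm$, the last statement follows from \eqref{inter} and $\mathsf G\circ y=y\,(-Pq^{y\partial_y})\circ\mathsf G$.
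For $\F_\pm^Z$, the rule $\Gamma(qU)=\lambda_{-1}(U)\Gamma(U)$ shows that $\Gamma_\pm^{-1}\y_\ell\Gamma_\pm$ is the operator \eqref{yZ}.

Let $v$ run over a basis of $K(Z)$, and let $\phi$ vanish on $X_-$ and represent $j_-(v)$.
The elements $\F_\pm^ZM\phi$ form a basis of $\Z_\pm$ over $\K_+((z^{\pm1}))[[Q,\theta]]$, because $\alpha_-$ is invertible and $\Gamma_\pm-1$ and $M_{s_\pm}-1$ are small.
By Lemma \ref{rel}(2), $y$ sends this basis into $\Z_\pm$.
Being semilinear, it preserves $\Z_\pm$.
The same argument with $j_+$ applies to $y^{-1}$.

By \eqref{yZ}, $y$ shifts the $z$-exponents by $\ell-r_\pm$.
So $\Z_\pm$ is a module over $A_0[[Q,\theta]]$ or over $A_\infty[[Q,\theta]]$, according to the line of Theorem 1 in which it appears.
Let $\mathbb E_0$ and $\mathbb E_\infty$ be the two right-hand sides in Theorem 1.
Let $\F:\TT\to\mathbb E_0\oplus\mathbb E_\infty$ collect the relevant maps, and put $m_i=\F M\phi_i$.
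We define $\MM$ as the $A[[Q,\theta]]$-span of the $m_i$.

\begin{prop}\label{gen}
We have $\F(\TT)\subset\MM$.
\end{prop}

\begin{proof}
Let $\mathbb N$ consist of all sums $\sum_\nu\nu n_\nu$, where $\nu$ runs over the monomials in $Q$ and $\Psi^k\theta^i$, and $n_\nu$ lies in the $A$-span of $\F M(K_{eq}(W))$.
Let $\mathbb N_+$ consist of such sums over $\nu\neq1$.
Then $\F(\TT)\subset\mathbb N$, and $\phi\mapsto\F M\phi$ defines a surjection $A\otimes K_{eq}(W)\to\mathbb N/\mathbb N_+$.

Up to a power of $-z$ and of $q$, the operator $\mathsf S_\pm$ is $Q^{a_\pm}\y_\ell^{\mp1}$.
Hence $\F(\mathsf S_\pm\TT)\subset\mathbb N_+$, and by Lemma \ref{rel}(1) the surjection factors through $A\otimes\bar K$.
By Lemma \ref{rel}(2), it also kills
\begin{equation}\label{relation}
y\,j_-(u)-j_+\big((-qz)^\ell u(qz)\big).
\end{equation}
For $u=z^nv$ with $v\in A\otimes K(Z)$, this element restricts to $Z$ as
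\[z^nv\,\big(y\,\alpha_-(z)-q^n(-qz)^\ell\alpha_+(z)\big).\]
The two terms in the bracket have exponents in $[0,r_-]$ and $[\ell-r_+,\ell]$.
So the bracket has width $w$.

Its extreme coefficients are units of $A\otimes K(Z)$.
This is clear when they come from one of the two terms.
Otherwise $\ell=r_\pm$, and such a coefficient is a unit times $1-q^cy$ plus a nilpotent, for some integer $c$.
We have inverted $1-q^cy$ in this case.

We can therefore divide by the bracket.
Modulo \eqref{relation}, every element of $A\otimes\bar K$ lies in $A\otimes\bar K^w$.
Thus $\mathbb N=\sum_iAm_i+\mathbb N_+$.
Iterating on the degree gives $\mathbb N=\MM$.
\end{proof}

\begin{prop}\label{basis}
The $m_i$ project to a basis of $\mathbb E_0$ over $A_0[[Q,\theta]]$, and to a basis of $\mathbb E_\infty$ over $A_\infty[[Q,\theta]]$.
\end{prop}

\begin{proof}
By completeness we may work modulo $\m$.
Multiplication by $\Gamma_\pm$ identifies $\Z_\pm/\m$ with $K(Z)\otimes\K_+((z^{\pm1}))$, and $\F^Z_\pm M\phi$ with $\phi_Z$.

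In $\mathbb E_0/\m$, consider the $\K_+[[y]]$-lattice with the following summands:
\[M_{t_+}\big(K(X_+)\otimes\K_+[[y]]\big),\quad z^{1-w}K(Z)\otimes\K_+[[z]],\quad K(Z)\otimes\K_+[[z^{-1}]].\]
The last two are included when $\Z_+$, respectively $\Z_-$, is present.
The lattice contains the images of the $m_i$.
Modulo $y$, the image of $\phi\in\bar K^w$ records $\kappa_+(\phi)$, the lowest $\langle\ell-r_+\rangle$ of the $w$ coefficients of $\phi_Z$, and the highest $\langle r_--\ell\rangle$ of them.

Suppose that all of these vanish.
By \eqref{width}, $\phi_Z$ then involves at most $r_+$ consecutive powers of $z$.
But $\phi=j_+(u)$ by \eqref{exact}, and a nonzero multiple of $\alpha_+$ has width at least $r_+$.
So $\phi=0$.
By \eqref{dim}, the $m_i$ give a basis of the lattice modulo $y$, and hence a basis of the lattice.

For $\mathbb E_\infty$ the proof is the same, with $y^{-1}$, $\kappa_-$, $\alpha_-$ and the second formula in \eqref{width}.
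\end{proof}

\begin{proof}[Proof of Theorem 1]
By Proposition \ref{basis}, $\MM$ is free and has the two stated expansions.
By Propositions \ref{shift} and \ref{gen}, it is preserved by $D_H$ and by $\xi_i=(1-q)\partial_i$.

Now set $q=1$.
The $\xi_i$ become commuting linear operators, and $\xi_im_1=m_i$.
So $\MM/(1-q)$ is cyclic over the algebra $\mathcal A$ that they generate.
It is thus identified with $\mathcal A$, which has the basis $\xi_i$.
On each summand, $\xi_i$ is quantum multiplication by $\partial_it_\pm$ or $\partial_is_\pm$.

It remains to see that $y$ acts on $\Z_\pm/(1-q)$ by a quantum multiplication.
If this summand is present, then $w>r_+$ or $w>r_-$.
So $\bar K^w$ contains $j_+(K(Z))$ or $j_-(z^{-r_-}K(Z))$, and the $\xi_im_1$ span the summand over $\Q((z^{\pm1}))[[Q,\theta]]$.
At $q=1$ the operator $y$ is linear over this ring and commutes with the $\xi_i$.
Therefore it is a polynomial in them.

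Thus each expansion of $\mathcal A$ is a subalgebra of the product of quantum K-rings.
Its product with $m_1$ is the whole ring.
So $m_1$ is a unit, and the subalgebra is everything.
\end{proof}

\section{Example: the blow-up of a point}

\subsection{Preparations}

We first compute $I_+$ modulo $\m$, for any simple wall-crossing.
Write $I_+(M\phi)\equiv\sum_{k\geq0}y^kI_k(\phi)$.

\begin{lemma}\label{lead}
We have $I_0=\kappa_+$, and for $k\geq1$
\[I_k(\phi)=\kappa_+j_-\left(\phi_Z(q^{-k}z)\,\frac{\prod_{c=1}^{k-1}\alpha_-(q^{-c}z)}{\prod_{c=1}^k\alpha_+(q^{-c}z)}\right).\]
The fraction is expanded in $z-1$, a power of which is killed by $\kappa_+j_-$.
\end{lemma}

\begin{proof}
By Lemma \ref{rel} and \eqref{inter}, $I_k$ factors through $\bar K$ and satisfies
\[I_k(z\phi)=q^{-k}P^{-1}I_k(\phi),\qquad I_kj_+(u)=I_{k-1}j_-(u(q^{-1}z)).\]
By the first equation, $I_kj_\pm$ extends to fractions with denominators $1-q^cz$, $c\neq k$.
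By \eqref{exact}, $(1-z)^N\phi$ is in the image of $j_+$ for large $N$.
Hence $I_k(\phi)=I_kj_+(\phi_Z/\alpha_+)$ for $k\ge1$.
Now apply the second equation and iterate, using $j_-(u)_Z=\alpha_-u$.
\end{proof}

\subsection{Computations via Theorem 1}

Let $\tilde X$ be the blow-up of a point in a variety $X$ of dimension $r\geq2$.
Then $\alpha_+=(1-z^{-1})^r$, $\alpha_-=1-z$ and $\kappa_+j_-(1)=1-P^{-1}$.
Modulo $\m$, Lemma \ref{lead} gives
\begin{equation}\label{series}
\F_+(M1)\equiv\sum_{k\geq0}y^k\big((-P)^kq^{k(k-1)/2}\big)^\ell\,\frac{\prod_{c=0}^{k-1}(1-q^{-c}P^{-1})}{\prod_{c=1}^k(1-q^cP)^r}.
\end{equation}

Next set $q=1$, still modulo $\m$, and consider the operator $p=z^{-1}$ on $\MM$.
By Propositions \ref{gen} and \ref{basis}, this module is $A\otimes\bar K$ modulo \eqref{relation}, with
\[\bar K=\{(\phi,u)\in K(X)\oplus\Q[z^{\pm1}]:\rk\phi=u(1)\}.\]
The classes $(\phi,0)$ span a submodule on which $p=1$.
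The quotient is cyclic, with the relation $y(1-z)=(-z)^\ell(1-z^{-1})^r$.
So the characteristic polynomial of $p$ is, up to sign, $(1-p)^{\dim K(X)}$ times
\[p(1-p)^{r-1}+y\quad\text{for }\ell=0,\qquad(1-p)^{r-1}-y\quad\text{for }\ell=1.\]

For $\ell=1$, the $r-1$ roots tend to $1$ at $y=0$, where they belong to $\tilde X$.
At $y=\infty$ they are the $r-1$ copies of the point.

For $\ell=0$, there is one more root, $p=-y+\cdots$, and it is the extra summand $\T_Z$ at $y=0$.
The polynomial is irreducible over $\Q(y)$, since it is monic and linear in $y$.
Therefore the summand $\T_{\tilde X}$ of $\MM$ is not defined over $\Q(y)$.
For $r=2$, its nontrivial eigenvalue is the Catalan series
\[\tfrac12\big(1+\sqrt{1+4y}\big)=1+y-y^2+2y^3-5y^4+\cdots.\]

\subsection{Comparing with direct computations}

For $\ell=0$, the series \eqref{series} has the form of Givental's series for $\mathcal O(-1)\to\mathbb P^{r-1}$ \cite{V}.

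Let $r=2$ and $\ell=1$.
The space of one-pointed maps in the class of $E$ is $E$ itself.
On it we have $L_0=P^2$, and the level contributes $-P$.
So the coefficient of $y$ in $J(0)$ is $(1-P)/(1-qP^2)$.
The series \eqref{series}, multiplied by $1-q$, gives $(1-q)(1-P)/(1-qP)^2$.
The two agree, because $(1-P)^3=0$ and
\[(1-qP)^2=(1-q)(1-qP^2)+q(1-P)^2.\]

\section{Rationality of the quantum product}

In this section $r_+\geq2$ and $r_-\le\ell\le r_+$.
This includes all blow-ups with $\ell=1$, and all flops with $\ell=r_+=r_-\ge2$.
Here $w=r_+$, and $\kappa_+$ identifies $\bar K^w$ with $K(X_+)$.
Let $B$ be the ring of Lemma \ref{cont} with $u=y$.
If $r_-<\ell<r_+$, let $B=\Q[y^{\pm1}]$ instead.
Let $t=\sum_it^i\kappa_+(\phi_i)$, with independent variables $\Psi^kt^i$.

\begin{thm}
The structure constants of $QK^{-\ell P}(X_+)_t$ lie in $B[[Q,t]]$.
The substitution $t=t_+(\theta)$ is an invertible change of variables over $B$.
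After this substitution and expansion at $y=\infty$, the ring becomes isomorphic to
\[QK^{-\ell P}(X_-)_{t_-}\times[\ell<r_+]\,QK^{N_+}(Z)_{s_+}\times[\ell>r_-]\,QK^{N_-}(Z)_{s_-}.\]
\end{thm}

Let $\mathsf U$ be the matrix with columns $\F_+M\phi_i$ in the basis $\kappa_+(\phi_i)$.
Write $\mathsf U=\mathsf U_0\mathsf L$, where $\mathsf U_0$ is the part of degree $0$ and $\mathsf L\equiv1$ modulo $\m$.

\begin{lemma}\label{U0}
The coefficients of $\mathsf U_0-1$ lie in $\K_-$, and $\mathsf U_01=1+O(q^{-2})$ at $q=\infty$.
\end{lemma}

\begin{proof}
The coefficient of $y^k$ in $\mathsf U_0\kappa_+(\phi)$ is $(-P)^{\ell k}q^{\ell\binom k2}I_k(\phi)$, and $\phi_Z$ has exponents in $(-r_+,0]$.
Let $k\geq1$ and apply Lemma \ref{lead}.
The order of this coefficient at $q=0$ is at least $(\ell-r_-)\binom k2\geq0$.
Its degree at $q=\infty$ is at most
\[\ell\tbinom k2+k(r_+-1)-r_+\tbinom{k+1}2\le-k.\]
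For $\phi=1$ the middle term is absent, and the degree is at most $-r_+k\le-2$.
\end{proof}

\begin{lemma}\label{Lrat}
The coefficients of $\mathsf L$ lie in $A[(1-q^n)^{-1}:n\geq1]$.
\end{lemma}

\begin{proof}
We use a difference equation, as in \cite{IMT}.
Let $H$ be the dual of $\omega$, linearized with weight $0$ on $Z$.
Compose $D_H$ with the substitution in Proposition \ref{shift}.
On $X_+$ this gives the operator $\kappa_+(H)q^{\deg}$, which commutes with $y$.
By Proposition \ref{gen},
\[\kappa_+(H)q^{\deg}\mathsf U=\mathsf U\mathsf D\]
for a matrix $\mathsf D$ over $A[[Q,\theta]]$.

Let subscripts denote the degree.
The matrix $\mathsf D_0=\mathsf U_0^{-1}\kappa_+(H)\mathsf U_0$ is unipotent, and
\[q^n\mathsf D_0\mathsf L_n-\mathsf L_n\mathsf D_0=\sum_{j<n}\mathsf L_j\mathsf D_{n-j}.\]
The operator applied to $\mathsf L_n$ on the left is $q^n-1$ plus a nilpotent.
The lemma follows by induction on $n$.
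\end{proof}

\begin{proof}[Proof of Theorem 2]
By Lemmas \ref{Lrat} and \ref{cont}, we can factor $\mathsf L=\mathsf L_-\mathsf L_+$ degree by degree.
Here $\mathsf L_\pm\equiv1$ modulo $\m$, the coefficients of $\mathsf L_--1$ are in $B\otimes\K_-$, and those of $\mathsf L_+$ are in $\R_+$.
If $r_-<\ell<r_+$, we use $\K=\K_+\oplus\K_-$ with coefficients in $\Q[y^{\pm1}]$ instead.

The columns of $\mathsf U_0\mathsf L_-=\mathsf U\mathsf L_+^{-1}$ lie in $\T^{-\ell P}_{X_+,t_+}$.
By Lemma \ref{U0}, this matrix differs from $1$ by terms in $\K_-$.
These two properties characterize $M_{t_+}$, so
\[M_{t_+}=\mathsf U_0\mathsf L_-.\]

At $q=\infty$ we have $M_{t_+}1=1-t_+/q+O(q^{-2})$.
By Lemma \ref{U0}, $-t_+$ is therefore the coefficient of $q^{-1}$ in $\mathsf L_-1$.
So $t_+\equiv0$ modulo $\m$, and $t_+$ has coefficients in $B$.
Since $\partial_i\mathsf U_0=0$, the operator
\[\partial_it_+\,\star=(1-q)\mathsf L_-^{-1}\partial_i\mathsf L_-\]
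has coefficients in $B$ as well.

Now substitute $\mathsf U=M_{t_+}\mathsf L_+$ in $(1-q)\partial_i\mathsf U1=\mathsf U\kappa_+(\phi_i)$.
At $q=1$ this gives $\partial_it_+\equiv\kappa_+(\phi_i)$ modulo $\m$.
Thus $t^i=\theta^i$ up to terms that involve $Q$ or have degree at least $2$.
The substitution is therefore invertible over $B$, compatibly with the Adams operations.
The $\partial_it_+$ form a basis, so the structure constants lie in $B[[Q,t]]$.

Finally, $\xi_i\mapsto\partial_it_+$ identifies $\mathcal A\otimes B[[Q,\theta]]$ with the quantum K-ring of $X_+$ over $B$.
The expansion of $\mathcal A$ at $y=\infty$ is given by Theorem 1.
\end{proof}

\section*{Appendix: Three lemmas on twisted cones}

\begin{proof}[Proof of Lemma \ref{cont}]
Modulo $1-q^N$, the element $1-q^iu^j$ divides $1-u^{jN}$.
So for $j\neq0$ it is invertible in $B[q]/(1-q^N)^N$, and this ring equals $\R_+/(1-q^N)^N$.
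The partial fraction decomposition follows.

In the Lefschetz--Kawasaki formula for a term of $J$ (see \cite{IX}), each cotangent line enters as a root of unity times a unipotent class.
Hence the term depends on $\t$ only modulo $(1-q^N)^N$, for a suitable $N$.
For the same reason, the Euler twists have coefficients in $B$.
So $J(\t)$ is defined.

The expansions at $u=0$ and at $u=\infty$ are injective.
They respect the decomposition, the Adams operations, and reduction modulo $(1-q^N)^N$.
Therefore they commute with $J$, which proves the equivalence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{QL}]
Each coefficient involves only finitely many terms of the input.
So it is enough to treat the input $\sum_{j=1}^su_j\t_j$, where the $\t_j$ have weight $0$ and the $u_j$ are new variables of weights $k_j$, with $\Psi^ku_j=u_j^k$.

Let $C_1,\dots,C_s$ be pairwise non-isogenous elliptic curves, and let $Y'=Y\times\prod_jC_j$.
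Take $u_j$ as the Novikov variable of $C_j$.
Genus $0$ maps to $Y'$ are constant in each $C_j$.
Hence pull-back sends $\L_Y$ into $\L_{Y'}$, and restriction to a fiber sends $\L_{Y'}$ into $\L_Y$.
Apply (G2) on $Y'$ to the product of $V$ with line bundles of degrees $k_j$ on the $C_j$.
We get
\[\sum_kh_k\,\Gamma(q^{k+1}\mu V^{-1})^{-n}\in\L_Y.\]
Since $\Gamma(qx)/\Gamma(q^{k+1}x)=e_k(x)$, part (1) follows from (G3).

The coefficients in (1) are rational in $\mu$, so by Lemma \ref{cont} we may expand them at $\mu=\infty$.
Multiply each monomial of weight $k$ by $\mu^{nk}$.
The effect on the Novikov variables is to multiply the twist by $\mu^{n\rk\V}$.
As $\mu\to\infty$,
\[\mu^ke_k(\mu V^{-1})\to(-V)^kq^{-k(k+1)/2},\qquad\frac{\mu^{\rk\V}}{\lambda_{-1}(\mu\V^\vee)}\to(-1)^{\rk\V}\det\V.\]
This proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{ARR}]
We have
\[\frac1{\lambda_{-1}(\mu^{-1}\V_1^\vee)}=\mu^{\rk\V_1}\cdot\frac{(-1)^{\rk\V_1}\det\V_1}{\lambda_{-1}(\mu\V_1)}.\]
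The first factor rescales the Novikov variables.
So we need (G3) with an additional level $V_1$ on both sides.

By (G3), the statement holds with the additional twist $1/\lambda_{-1}(\nu\V_1^\vee)$ on both sides, for small $\nu$.
The factor $\Gamma$ that relates the two cones does not involve $\nu$.
By Lemma \ref{cont}, the statement then holds over rational functions of $\nu$.
Rescale $Q^d$ by $\nu^{\deg_dV_1}$, take an input independent of $\nu$, and let $\nu\to\infty$.
As in the previous proof, the additional twist tends to the level $V_1$.
\end{proof}

\end{document}
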